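\documentclass[a4paper,10pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rque}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zl}{\Z_\ell}
\newcommand{\Zlb}{\overline{\Z}_\ell}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fqb}{\overline{\mathbb{F}}_q}
\newcommand{\Flb}{\overline{\mathbb{F}}_\ell}
\newcommand{\Gb}{\mathbf{G}}
\newcommand{\Tb}{\mathbf{T}}
\newcommand{\Ub}{\mathbf{U}}
\newcommand{\Bb}{\mathbf{B}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Lb}{\mathbf{L}}
\newcommand{\Dt}{\mathbb{D}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Cc}{\mathcal{C}}
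\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\unip}{\mathrm{unip}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Tilt}{Tilt}
\DeclareMathOperator{\tr}{tr}

\title[Generic unipotent representations and the derived Hecke algebra]{Generic unipotent representations of $p$-adic groups and commutativity of the derived Hecke algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.} Let $G$ be a simply connected, absolutely almost simple group over a local field with residue field $\Fq$, and let $\ell \nmid q$ be a very good prime. We show that the unipotent representations of $G$ over $\Zlb$ form the fibre at $t=q$ of a family of categories that depends only on the affine Coxeter diagram of $G$ and its Frobenius action. Modulo any power of $\ell$, this family is $\ell$-adically locally constant away from roots of unity. We then prove that Venkatesh's derived spherical Hecke algebra is graded commutative. This holds for every unramified reductive group and every coefficient ring in which $q$ is invertible. The family of categories extends the result to residually split simply connected groups, at very good primes.

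\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field with residue field $\Fq$ of characteristic $p$, and let $G$ be a connected reductive group over $F$. The complex unipotent representations of $G(F)$ remember little about $F$ and $G$. They are modules over affine Hecke algebras that can be read off from $q$ and the local Dynkin diagram \cite{Lu}, and ramified groups give nothing new \cite{So}. For coefficients of characteristic $\ell\neq p$ this description breaks down, since taking invariants under a parahoric subgroup need not be exact.

The failure of exactness is measured by the \emph{derived Hecke algebra} of Venkatesh \cite{Ve},
\[
\Hc(G,K;\Lambda)=\Ext^*_{G(F)}\big(\cInd_K^{G(F)}\Lambda,\ \cInd_K^{G(F)}\Lambda\big),
\]
where $K$ is a special parahoric subgroup and $\Ext$ is taken among smooth $\Lambda$-linear representations. Venkatesh proved that it is graded commutative when $G$ is split, $\Lambda=\Z/\ell^m$, $q\equiv 1 \bmod \ell^m$ and $\ell$ does not divide the order of the Weyl group. He left the general case open.

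This paper addresses two questions. How does the modular unipotent category depend on $F$ and $G$? Is the derived Hecke algebra always graded commutative?

\subsection{The generic category}

Let $G$ be simply connected and absolutely almost simple. Its \emph{type} is the triple $\Dt=(W,S,\sigma)$, where $(W,S)$ is the affine Weyl group of $G$ over the completed maximal unramified extension $\breve F$, and $\sigma$ is the action of Frobenius on $S$. The type forgets the arrows of the local Dynkin diagram. Let $W_0$ be the finite quotient of $W$ by its translations.

We call $\ell$ \emph{very good} for $\Dt$ if $\ell$ is odd, $\ell\neq 3$ when $W_0$ is exceptional, $\ell\neq5$ when $W_0$ has type $E_8$, and $\ell\nmid n+1$ when $W_0$ has type $A_n$.

\subsubsection{Frobenius as a parameter}
Our starting point is an idea of Eteve \cite{Et4}. The unipotent representations of a finite reductive group are the trace of Frobenius on a category of Soergel bimodules. This category does not depend on $q$, and Frobenius acts on it through an Adams operation $\psi_q$ that makes sense for any $\ell$-adic unit $\gamma$ in place of $q$.

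We apply this simultaneously to the reductive quotients of all standard parahoric subgroups, and we glue the resulting traces along an alcove. For a $\Zlb$-algebra $\Lambda$ and $\gamma\in\Zl^\times$, this produces an abelian category $\Cc_\Lambda(\Dt,\gamma)$, see Definition \ref{def:generic}. No local field enters its definition.

\begin{thm}\label{thm:A}
Let $\ell$ be very good for $\Dt$ and let $\Lambda$ be a $\Zlb$-algebra.
\begin{enumerate}
\item For every group $G/F$ of type $\Dt$ with $p\neq\ell$, there is an equivalence
\[
\Rep^{\unip}_\Lambda(G(F))\cong\Cc_\Lambda(\Dt,q).
\]
\item Suppose that $\ell^m\Lambda=0$ and that $\gamma\in\Zl^\times$ is not a root of unity. There is an integer $n=n(\Dt,\ell,m,\gamma)$ such that $\Cc_\Lambda(\Dt,\gamma)=\Cc_\Lambda(\Dt,\gamma')$ whenever $\gamma'\equiv\gamma \bmod \ell^n$.
\item The equivalences between different groups obtained from (1) and (2) match the representations $\cInd_{P}^{G(F)}\Lambda$, for corresponding standard parahoric subgroups $P$.
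\end{enumerate}
\end{thm}

Points (1) and (3) are proved in Section \ref{ssec:padic}, and point (2) in Section \ref{ssec:constancy}.

\begin{corol}\label{cor:A}
Let $G/F$ and $G'/F'$ have the same type $\Dt$, with residue cardinalities $q$ and $q'$ prime to a very good prime $\ell$.
\begin{enumerate}
\item If $q=q'$, then $\Rep^{\unip}_{\Zlb}(G(F))\cong\Rep^{\unip}_{\Zlb}(G'(F'))$.
\item If $q'$ is $\ell$-adically close enough to $q$, the same holds with coefficients in $\Zlb/\ell^m$ or $\Flb$. The residue characteristics may differ.
\item Fix $\Dt,\ell,m$ and $c$. The categories $\Rep^{\unip}_{\Zlb/\ell^m}(G(F))$, for all $G/F$ of type $\Dt$ with $v_\ell(q^{\ell-1}-1)\leq c$, fall into finitely many equivalence classes.
\end{enumerate}
\end{corol}

\begin{proof}
The first two points are immediate from Theorem \ref{thm:A}. For the third, the set of $\gamma\in\Zl^\times$ with $v_\ell(\gamma^{\ell-1}-1)\leq c$ is compact and contains no root of unity.
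\end{proof}

For example, at odd $\ell$, a ramified special unitary group in $2n+1$ variables has the same unipotent $\Zlb$-representations as the split group $\mathrm{Sp}_{2n}$. This includes wild ramification.

\subsection{The derived Hecke algebra}

\begin{thm}\label{thm:B}
The algebra $\Hc(G,K;\Lambda)$ is graded commutative in each of the following cases.
\begin{enumerate}
\item $G$ is any unramified connected reductive group, $K$ is hyperspecial, and $\Lambda$ is any commutative ring in which $p$ is invertible.
\item $G$ is simply connected, absolutely almost simple and residually split (that is, $\sigma=\id$), $K$ is a special parahoric subgroup, and $\Lambda$ is a $\Zl$-algebra for a very good prime $\ell\neq p$.
\end{enumerate}
\end{thm}

Case (1) settles the question in Venkatesh's setting, with no condition on $q$ or on $\ell\neq p$. Case (2) covers the ramified quasi-split groups that are simply connected and absolutely almost simple.

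The proof first changes the group and the field, so as to reach a constant group over $\Fq((\varpi))$. In case (2) this step is Theorem \ref{thm:A}. In case (1) the finite groups involved do not change, and the more elementary Proposition \ref{prop:unram} is enough. We then let two copies of $\Hc$ act on the cohomology of the groupoid of $G$-bundles on $\mathbb{P}^1$, through modifications at $0$ and at $1$. These two actions commute. We show that they are equal and faithful.

\begin{rque}
We do not treat ramified groups at primes that are not very good. Theorem \ref{thm:A} is proved only for simply connected groups, and it makes no claim over $\Zlb$ when $q\neq q'$.
\end{rque}

\subsection{Relation to other work}

\subsubsection{Finite groups}
The automorphism $\psi_\gamma$, and local constancy in $q$ for finite reductive groups, are due to Eteve \cite{Et4}, in answer to a question of Rouquier. That paper does not treat $p$-adic groups. An equivalence for each reductive quotient separately would not suffice here, because the equivalences must be compatible along all chains of facets. We therefore work with the horizontal trace of \cite{BHLZ,BPW}, for which these compatibilities are strict. The gluing is the theory of coefficient systems of Meyer--Solleveld \cite{MS} and Lanard \cite{La}.

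\subsubsection{Spectral descriptions}
For $\mathrm{GL}_n$, Vign\'eras \cite{Vi} described the simple modular unipotent representations through an affine Schur algebra. Feng \cite{Fe} and Zhu \cite{Zh2} proposed descriptions of $\Hc$ in terms of Langlands parameters. Zhu \cite{Zh3} proved the unipotent categorical local Langlands correspondence for unramified groups with $\Flb$-coefficients, under restrictions on $\ell$. In that range one should be able to read parts of Theorems \ref{thm:A} and \ref{thm:B} on the spectral side. We use no spectral description. To our knowledge, the cases of small $\ell$ in Theorem \ref{thm:B}, of coefficients $\Z/\ell^m$ for general $q$, and of ramified groups are not covered by earlier work.

\subsubsection{The projective line}
It is classical that the unramified automorphic forms on $\mathbb{P}^1$ are free of rank one over the spherical Hecke algebra; see \cite{Pr} and its references. Lemma \ref{lem:faithful} is a cohomological form of the injectivity in this statement. Deducing commutativity by moving points on a curve is the fusion principle of Beilinson and Drinfeld \cite{MV}. In our argument the two points never collide.

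\subsection{Notation}\label{ssec:notation}

In Sections \ref{sec:hecke} and \ref{sec:generic} we fix $\Dt$ and a very good prime $\ell$. Let $Q$ be the translation lattice of $W$ and put $Q_\ell=Q\otimes\Zl$. The letters $J,J'$ denote $\sigma$-stable proper subsets of $S$.

For $G/F$ of type $\Dt$, the $J$ index the faces of an alcove. We write $P_J$ for the corresponding parahoric subgroup and $P_J^+$ for its pro-$p$ radical. Then $P_J/P_J^+=\Gb_J^{\Fr}$, where $\Gb_J$ is a connected reductive group over $\Fqb$ with Weyl group $W_J$ and Frobenius $\Fr$. All the $\Gb_J$ share a maximal torus $\Tb=\Gb_\emptyset$, and they have compatible Borel subgroups $\Bb_J=\Tb\Ub_J$. For $J\subset J'$, the group $\Gb_J$ is a standard Levi subgroup of $\Gb_{J'}$. We choose an $\Fr$-stable family of root vectors indexed by $S$. It pins all the $\Gb_J$ at once.

A representation of $\Gb_J^{\Fr}$ over a $\Zlb$-algebra is \emph{unipotent} if it lies in the sum of the $\ell$-blocks containing a unipotent character. Harish-Chandra restriction preserves this direct factor and its complement \cite{BM}. A smooth representation $V$ of $G(F)$ is \emph{unipotent} if it is generated by the subspaces $V^{P_J^+}$ and all of these are unipotent.

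\section{Hecke categories of the faces}\label{sec:hecke}

\subsection{Soergel bimodules and the generic Frobenius}

Let $R_0=\Zl[[Q_\ell]]$ be the completed group algebra and let $R=R_0\otimes_{\Zl}\Zlb$. We write $e^y\in R_0$ for the image of $y\in Q_\ell$. The group $W$ acts on these rings through $W_0$. To a word $X=(s_1,\dots,s_k)$ in $S$ we attach the Bott--Samelson bimodule
\[
R\otimes_{R^{s_1}}R\otimes_{R^{s_2}}\cdots\otimes_{R^{s_k}}R .
\]

\begin{defi}
The category $\Sc_J$ has as objects the words in $J$, and as morphisms the maps of bimodules. It is monoidal under concatenation, which we denote by $*$.
\end{defi}

For $J\subset J'$, the category $\Sc_J$ is a full monoidal subcategory of $\Sc_{J'}$. Since $\ell$ is odd, $R$ is a Frobenius extension of $R^s$. Hence every word $X$ has a dual $X^\vee$, which is the reversed word.

Following \cite{Et4}, for $\gamma\in\Zl^\times$ we define an automorphism of $R_0$, and hence of $R$, by
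\begin{equation}\label{eq:psi}
\psi_\gamma(e^y)=e^{\gamma y}=\sum_{i\geq0}\binom{\gamma}{i}(e^y-1)^i .
\end{equation}
We put $\Psi_\gamma=\psi_\gamma\circ\sigma$. Applying $\Psi_\gamma$ to every tensor factor gives a semilinear bijection from the bimodule of $X$ to that of $\sigma(X)$. Conjugating morphisms by these bijections defines a strict monoidal automorphism $\Psi_\gamma$ of $\Sc_J$. It commutes with the inclusions $\Sc_J\subset\Sc_{J'}$.

\subsection{\'Etale realization}

Fix $G/F$ of type $\Dt$ with $p\neq\ell$.

\begin{lem}\label{lem:lattice}
We have $X_*(\Tb)\otimes\Zl=Q_\ell$, compatibly with $W$ and $\sigma$. Moreover, $\ell$ is not a torsion prime for the dual group of any $\Gb_J$.
\end{lem}

\begin{proof}
Let $T$ be the centralizer of a maximal split torus over $\breve F$, and let $I$ be the inertia group. Then $X_*(\Tb)=X_*(T)^I$, and $Q=X_*(T)_I$ because $G$ is simply connected. The natural map between them becomes an isomorphism after inverting the order of the image of $I$ in $\Aut(X_*(T))$. This order divides $2$, except in type $\tilde G_2$, where it divides $6$. The first claim follows.

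The simple root and coroot attached to $s\in S$ have pairing $2$. So they generate the $(-1)$-eigenlines of $s$ in the dual of $Q_\ell$ and in $Q_\ell$. Up to $\ell$-adic units, they therefore agree with those of the split group having the same affine Weyl group.

For that group, since $\ell$ is very good, the roots indexed by $S$ span the dual of $Q_\ell$. They satisfy a single relation, whose coefficients are $\ell$-adic units. Any proper subset of them is thus part of a basis. Hence the fundamental group of the dual of $\Gb_J$ has no $\ell$-torsion. Finally, the torsion primes of a root system with Weyl group $W_J$ are bad for $W_0$.
\end{proof}

Fix a topological generator of $\Zl(1)$, and an Artin--Schreier sheaf defined over $\mathbb{F}_p$. Let $\mathbb{H}_J$ be the monoidal category of free-monodromic unipotent $\Zlb$-sheaves on $\Ub_J\backslash\Gb_J/\Ub_J$ \cite{BY,Et1}. Let $\Tilt_J$ be its subcategory of tilting objects.

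Let $\Wc_J$ be the category of free-monodromic unipotent sheaves on $\Gb_J/\Ub_J$ that are equivariant for the opposite unipotent group $\Ub_J^-$, against the Whittaker character given by the pinning. Restriction to $\Tb$ identifies $\Wc_J$ with the derived category of $R$-modules. Right convolution on $\Wc_J$ then defines Soergel's monoidal functor $\mathbb{V}_J$ from $\mathbb{H}_J$ to complexes of $R$-bimodules.

\begin{thm}[\cite{BY}, \cite{BR}, {\cite[Section 3]{Et3}}]\label{thm:soergel}
Assume that $\ell$ is not a torsion prime for the dual group of $\Gb_J$. Then $\mathbb{V}_J$ is a monoidal equivalence from $\Tilt_J$ onto the category of direct summands of finite sums of objects of $\Sc_J$. Every object is a direct summand of a finite sum of reduced words.
\end{thm}

\begin{lem}\label{lem:whittaker}
There are monoidal isomorphisms $\mathbb{V}_{J'}|_{\Tilt_J}\cong\mathbb{V}_J$ for $J\subset J'$, and $\mathbb{V}_J\circ\Fr_*\cong\Psi_q\circ\mathbb{V}_J$. The former are transitive in chains and commute with the latter.
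\end{lem}

\begin{proof}
Let $\Pb\subset\Gb_{J'}$ be the standard parabolic subgroup with Levi factor $\Gb_J$. Consider the closed embedding
\[
i:\Gb_J/\Ub_J=\Pb/\Ub_{J'}\longrightarrow\Gb_{J'}/\Ub_{J'}.
\]
The Whittaker character of $\Ub_{J'}^-$ restricts to that of $\Ub_J^-$. So $i^*$ sends $\Wc_{J'}$ to $\Wc_J$. It commutes with restriction to $\Tb$, and hence is an equivalence.

The category $\mathbb{H}_J$ consists of the objects of $\mathbb{H}_{J'}$ supported on $\Pb$. By base change, $i^*$ is linear for right convolution with such objects. This gives the first isomorphism. It is transitive because the embeddings $i$ are.

The pinning and the Artin--Schreier sheaf are $\Fr$-stable. So $\Fr_*$ acts on $\Wc_J$, compatibly with convolution and with $i^*$. It acts on $\pi_1(\Tb)_\ell=Q_\ell$ by $q\sigma$. This gives the second isomorphism and the compatibility.
\end{proof}

\section{Generic representations}\label{sec:generic}

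\subsection{Horizontal traces}

\begin{defi}
The category $\Tc_J(\gamma)$ has the same objects as $\Sc_J$. Its morphisms are
\[
\Hom_{\Tc_J(\gamma)}(X,Y)=\Big(\bigoplus_{Z}\Hom_{\Sc_J}(Z*X,\ Y*\Psi_\gamma Z)\Big)\Big/\sim ,
\]
where $Z$ runs over the words in $J$. We write $[Z,f]$ for the class of $f$. The relations are
\begin{equation}\label{eq:slide}
[Z,\ f\circ(u*\id_X)]=[Z',\ (\id_Y*\Psi_\gamma u)\circ f]
\end{equation}
for $u:Z\to Z'$ and $f:Z'*X\to Y*\Psi_\gamma Z$. Composition is given by
\[
[Z',f']\circ[Z,f]=[Z'*Z,\ (f'*\id)\circ(\id*f)].
\]
\end{defi}

The inclusions $\Sc_J\subset\Sc_{J'}$ induce functors $\Tc_J(\gamma)\to\Tc_{J'}(\gamma)$, which compose strictly. A \emph{$\Tc_J(\gamma)$-module over $\Lambda$} is a $\Zlb$-linear contravariant functor from $\Tc_J(\gamma)$ to $\Lambda$-modules.

\begin{defi}\label{def:generic}
An object of $\Cc_\Lambda(\Dt,\gamma)$ is a family of $\Tc_J(\gamma)$-modules $M_J$ over $\Lambda$, together with isomorphisms $M_J\cong M_{J'}|_{\Tc_J(\gamma)}$ for $J\subset J'$ that are transitive in chains.
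\end{defi}

We call a module $M$ \emph{trivial} if it vanishes on nonempty words and $M(\emptyset)=\Lambda$, with $R$ acting through the augmentation.

\begin{lem}\label{lem:unique}
Any two trivial $\Tc_J(\gamma)$-modules are isomorphic.
\end{lem}

\begin{proof}
We must show that the action of an endomorphism $[Z,f]$ of $\emptyset$ is determined. If $Z$ is empty, then $f\in R$ and the action is prescribed.

Otherwise, let $f':Z*Z^\vee*Z\to\Psi_\gamma Z$ be the evaluation followed by $f$. By the zigzag identity, $[Z,f]$ is the coevaluation $\emptyset\to Z^\vee*Z$ followed by $[Z,f']$. It factors through a nonempty word, so it acts by zero.
\end{proof}

\subsection{The finite quotients}

Fix $G/F$ of type $\Dt$ with $p\neq\ell$, and let $L(g)=g^{-1}\Fr(g)$. For $A\in\mathbb{H}_J$ put
\[
\tr_J(A)=\RG_c(\Gb_J/\Ub_J,\ L^*A),
\]
shifted by a constant that depends only on $\Tb$. This is a complex of $\Zlb[\Gb_J^{\Fr}]$-modules. The shift is chosen so that the unit object is sent to the induction of $\Zlb[\Tb^{\Fr}_\ell]$ from $\Bb_J^{\Fr}$, in degree $0$. The ring $R$ acts on this module through $\Tb^{\Fr}_\ell$.

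The complex $\tr_J(A*B)$ is computed on pairs $(g_1\Ub_J,g_2\Ub_J)$. The map $(g_1,g_2)\mapsto(g_2,\Fr g_1)$ gives the cyclicity isomorphism
\[
\tr_J(A*B)\cong\tr_J(B*\Fr_*A).
\]
Using Theorem \ref{thm:soergel} and Lemma \ref{lem:whittaker}, we attach to a morphism $[Z,f]:X\to Y$ of $\Tc_J(q)$ the composite
\[
\tr_J X\to\tr_J(Z^\vee*Z*X)\xrightarrow{f}\tr_J(Z^\vee*Y*\Psi_qZ)\cong\tr_J(Y*\Psi_qZ*\Psi_qZ^\vee)\to\tr_JY .
\]

\begin{thm}[\cite{Et1}, \cite{Et2}, \cite{Zh3}]\label{thm:trace}
For $X$ tilting, $\tr_J(X)$ is a finitely generated projective unipotent module in degree $0$. These modules generate the unipotent representations of $\Gb_J^{\Fr}$. The construction above is a fully faithful functor from $\Tc_J(q)$ to $\Zlb[\Gb_J^{\Fr}]$-modules.
\end{thm}

Projectivity and generation are \cite[Theorem 1.2.4]{Et2}. Full faithfulness is the degree $0$ part of the identification of the categorical trace of Frobenius with representations of $\Gb_J^{\Fr}$ \cite[Theorem 1.3.1]{Et1}. Indeed, morphisms in that trace are computed by a cyclic bar complex \cite[Corollary 7.92]{Zh3}, whose $H^0$ is the quotient by \eqref{eq:slide}. The same computation is used in \cite{Et4}.

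It follows that the functor
\[
\Phi_J:V\longmapsto\Hom_{\Gb_J^{\Fr}}(\tr_J(-),V)
\]
is an equivalence from $\Rep^{\unip}_\Lambda(\Gb_J^{\Fr})$ to the category of $\Tc_J(q)$-modules over $\Lambda$.

\begin{lem}\label{lem:induction}
The equivalences $\Phi_J$ intertwine Harish-Chandra restriction with restriction along $\Tc_J(q)\to\Tc_{J'}(q)$, through isomorphisms that are transitive in chains.
\end{lem}

\begin{proof}
Let $\Pb\subset\Gb_{J'}$ be as in Lemma \ref{lem:whittaker}. If $L(g)\in\Pb$, then $g\Pb$ is $\Fr$-stable, and so it contains a rational point by Lang's theorem. Hence
\begin{equation}\label{eq:ind}
\{g\Ub_{J'}: L(g)\in\Pb\}=\Gb_{J'}^{\Fr}\times^{\Pb^{\Fr}}(\Gb_J/\Ub_J).
\end{equation}
For $A\in\mathbb{H}_J$ this gives $\tr_{J'}(A)\cong\Ind_{\Pb^{\Fr}}^{\Gb_{J'}^{\Fr}}\tr_J(A)$, naturally in $A$. These isomorphisms are transitive, since the identifications \eqref{eq:ind} are.

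Now let $A,B\in\mathbb{H}_J$. The pairs that contribute to $\tr_{J'}(A*B)$ satisfy $g_1\Pb=g_2\Pb=\Fr(g_1)\Pb$. So this space of pairs decomposes as in \eqref{eq:ind}, and the map $(g_1,g_2)\mapsto(g_2,\Fr g_1)$ respects the decomposition. Thus our isomorphisms commute with cyclicity, and they are natural for all morphisms of $\Tc_J(q)$. Frobenius reciprocity concludes the proof.
\end{proof}

\begin{lem}\label{lem:trivial}
The equivalence $\Phi_J$ sends the trivial representation $\Lambda$ to a trivial module.
\end{lem}

\begin{proof}
The value on the empty word is clear from the description of $\tr_J$ on the unit object.

Let $X$ be a nonempty word. Since $\tr_J(X)$ is projective, it suffices to show that its derived $\Gb_J^{\Fr}$-coinvariants vanish. The Lang map identifies $\Gb_J^{\Fr}\backslash\Gb_J$ with $\Gb_J$, and $\Ub_J$ is an affine space. So these coinvariants are $\RG_c(\Gb_J,X)$ up to shift.

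Up to shift, $\RG_c(\Gb_J,-)$ takes convolution to tensor product. We may therefore assume that $X=(s)$. The image of this object on the flag variety is the rank one tilting sheaf on a projective line. Its cohomology is zero.
\end{proof}

\subsection{Gluing along an alcove}\label{ssec:padic}

We use the following theorem, in which $G$ is any connected reductive group and $p$ is invertible in $\Lambda$. Recall that the depth zero representations form a direct factor of all smooth representations.

\begin{thm}[\cite{MS}, \cite{La}]\label{thm:lanard}
The functor $V\mapsto(V^{P_f^+})_f$, where $f$ runs over the facets of the reduced building, is an equivalence from the depth zero representations of $G(F)$ to the $G(F)$-equivariant coefficient systems $(V_f)$ with the following two properties. The group $P_f^+$ acts trivially on $V_f$. For $f\subset\overline{f'}$, the transition map identifies $V_{f'}$ with $V_f^{P_{f'}^+}$.
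\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:A}, points (1) and (3)]
Since $G$ is simply connected, a closed alcove is a strict fundamental domain for the building, and the stabilizers of its faces are the $P_J$. By Theorem \ref{thm:lanard}, a depth zero representation is therefore the same as a family of representations $V_J$ of $\Gb_J^{\Fr}$, with transitive identifications of $V_J$ with the Harish-Chandra restriction of $V_{J'}$.

Every such family splits into its unipotent part and a complement. So $\Rep^{\unip}_\Lambda(G(F))$ is a direct factor of all smooth representations, and it corresponds to the unipotent families. By Lemma \ref{lem:induction}, the functors $\Phi_J$ identify these families with $\Cc_\Lambda(\Dt,q)$. This proves (1).

The object $\cInd_{P_J}^{G(F)}\Lambda$ represents the functor $V\mapsto\Hom_{\Gb_J^{\Fr}}(\Lambda,V_J)$. By Lemma \ref{lem:trivial}, this is the functor $(M_J)\mapsto\Hom(\mathbf{1},M_J)$, where $\mathbf{1}$ is a trivial module. By Lemma \ref{lem:unique} it does not depend on $G/F$. The equality of categories in (2), proved below, respects the words and the action of $R$ on the empty word. So it preserves trivial modules, and (3) follows from the Yoneda lemma.
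\end{proof}

For unramified groups with the same residue field, the traces are not needed, and there is no condition on $\ell$.

\begin{prop}\label{prop:unram}
Let $G/F$ be unramified, with a reductive model $\mathcal{G}$ over $\mathcal{O}_F$ whose special fibre is $\Gb$. Let $p$ be invertible in $\Lambda$. The depth zero representations of $G(F)$ and of $\Gb(\Fq((\varpi)))$ form equivalent categories. The equivalence matches the compact inductions of $\Lambda$ from $\mathcal{G}(\mathcal{O}_F)$ and from $\Gb(\Fq[[\varpi]])$.
\end{prop}

\begin{proof}
Choose a uniformizer $\varpi$ of $F$, and a pinning of $\mathcal{G}$ with torus $T$. Choose an alcove in the corresponding apartment whose closure contains the vertex of $\mathcal{G}$. Let $N$ be the stabilizer of this alcove in the normalizer of $T$, modulo the pro-$p$ radical of $T(\mathcal{O}_F)$.

Every facet is conjugate to a face of the alcove. An element of $G(F)$ that carries one face to another is the product of an element of $N$ and an element of a parahoric subgroup. So, by Theorem \ref{thm:lanard}, a depth zero representation amounts to the following data:
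\begin{itemize}
\item a family $(V_J)$ as above, indexed by the faces of the alcove;
\item a compatible action of $N$ permuting the $V_J$, which on $\Tb^{\Fr}$ is the given action.
\end{itemize}
It remains to see that the groups $\Gb_J$, their inclusions, the group $N$ and its action depend only on $\Gb$.

Over $\Fqb$, the group $\Gb_J$ is pinned by the maps $c\mapsto x_\alpha(c\varpi^k)$, where $\alpha+k$ runs over the simple affine roots in $J$. Its based root datum and its Frobenius action are determined by those of $\Gb$. The isomorphism theorem identifies these pinned groups for the two fields, uniquely and hence compatibly with inclusions.

Next, $N$ is the stabilizer of the alcove in $(X_*(\Tb)\rtimes N_{\Gb}(\Tb)(\Fqb))^{\Fr}$, where $\lambda\in X_*(\Tb)$ stands for $\varpi^\lambda$. Let $n\in N_{\Gb}(\Tb)(\Fqb)$ have image $w$ in the Weyl group. Modulo higher powers of $\varpi$, the element $\varpi^\lambda n$ conjugates
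\[
x_\alpha(c\varpi^k)\quad\text{to}\quad x_{w\alpha}(c'\varpi^{k+\langle w\alpha,\lambda\rangle}),
\]
where $n\,x_\alpha(c)\,n^{-1}=x_{w\alpha}(c')$ in $\Gb$. This determines the action of $N$ on the $\Gb_J$, independently of $F$.

Finally, the two compact inductions represent the same functor on these data, namely the $\Gb(\Fq)$-invariants at the chosen vertex.
\end{proof}

\subsection{Local constancy}\label{ssec:constancy}

The categories $\Sc_J$ and $\Tc_J(\gamma)$ are obtained by extension of scalars from the same constructions over $R_0$. In this subsection we work with these $\Zl$-forms.

Let $C=R_0^{W_0}$. It is a complete noetherian local ring, with maximal ideal $\nf$ and residue field $\mathbb{F}_\ell$, and $R_0$ is finite over it. Its left and right actions agree on every word. So all the $\Sc_J$ are $C$-linear monoidal categories with finitely generated morphism spaces. For $\gamma\in\Zl^\times$, consider the ideal
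\[
\af_\gamma=(\ell^m,\ z-\Psi_\gamma z\ :\ z\in C)\subset C .
\]

\begin{lem}\label{lem:open}
The ideal $\af_\gamma$ kills all morphisms of $\Tc_J(\gamma)/\ell^m$. If $\gamma$ is not a root of unity, there is an integer $M$ such that $\nf^M\subset\af_{\gamma'}$ for all $\gamma'$ close to $\gamma$.
\end{lem}

\begin{proof}
For the first claim, take $u=z\cdot\id_Z$ in \eqref{eq:slide}.

Let $\mathfrak{p}\supset\af_\gamma$ be a prime ideal. Choose a prime $\mathfrak{P}$ of $R_0$ above it, and let $x:R_0\to R_0/\mathfrak{P}$ be the projection. The maps $x$ and $x\circ\Psi_\gamma$ take values in a domain and agree on $R_0^{W_0}$. Hence $x\circ\Psi_\gamma=x\circ w$ for some $w\in W_0$. So $x$ factors through the group algebra over $\Z/\ell^m$ of
\[
Q_\ell/(\gamma\sigma-w)Q_\ell .
\]
This group is finite, because $\sigma^{-1}w$ has finite order and $\gamma$ is not a root of unity. Thus $\mathfrak{p}=\nf$, and $\nf^M\subset\af_\gamma$ for some $M$.

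By \eqref{eq:psi}, the action of $\Zl^\times$ on $R_0$, and hence on $C$, is continuous. For $\gamma'$ close to $\gamma$ we therefore have $\Psi_{\gamma'}\equiv\Psi_\gamma \bmod \nf^{M+1}$ on $C$. Then $\nf^M\subset\af_{\gamma'}+\nf^{M+1}$, and Nakayama's lemma applies.
\end{proof}

\begin{lem}\label{lem:continuity}
For every $M$, there is an open subgroup $\Omega\subset\Zl^\times$ such that $\psi_c$ acts as the identity on $\Sc_J/\nf^M$ for all $c\in\Omega$ and all $J$.
\end{lem}

\begin{proof}
First fix two words $X$ and $Y$. By the Artin--Rees lemma, there is an $M'$ such that every morphism $X\to Y$ with image in $\nf^{M'}Y$ lies in $\nf^M\Hom(X,Y)$. For $c$ close to $1$, the map $\psi_c$ is the identity on the finite ring $R_0/\nf^{M'}R_0$, and hence on $X/\nf^{M'}X$ and $Y/\nf^{M'}Y$. It is then the identity on $\Hom(X,Y)/\nf^M$.

There are finitely many $J$, so we may fix one. Let $N$ be the length of the longest element of $W_J$. Choose $\Omega$ that works for all pairs of words of length at most $N+1$. Call a morphism \emph{fixed} if its class modulo $\nf^M$ is $\Omega$-invariant. Fixed morphisms are stable under sums, composition and $*$.

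We claim that the identity of every word is a sum of composites $a_ib_i$ of fixed morphisms passing through reduced words. For words of length at most $N+1$, this follows from the last assertion of Theorem \ref{thm:soergel}, which descends to $\Zl$ by faithful flatness.

For a longer word $X*(s)$, apply the induction hypothesis to $X$. The identity of $X*(s)$ is then the sum of the $(a_i*\id)(b_i*\id)$. These pass through words of length at most $N+1$, to which the first case applies. This proves the claim.

Any morphism $f$ can now be written as $\sum_{i,j} a_i(b_ifa'_j)b'_j$. The middle terms are morphisms between reduced words, so they are fixed. Hence $f$ is fixed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}, point (2)]
Choose $M$ as in Lemma \ref{lem:open} and $\Omega$ as in Lemma \ref{lem:continuity}. Let $\gamma'\in\gamma\Omega$ be close to $\gamma$.

By Lemma \ref{lem:open}, the ideal $\nf^M$ kills both $\Tc_J(\gamma)/\ell^m$ and $\Tc_J(\gamma')/\ell^m$. These two categories are therefore the horizontal traces of $\Sc_J/(\ell^m,\nf^M)$ for $\Psi_\gamma$ and for $\Psi_{\gamma'}$. By Lemma \ref{lem:continuity}, the two automorphisms of this quotient coincide. So
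\[
\Tc_J(\gamma)/\ell^m=\Tc_J(\gamma')/\ell^m
\]
for all $J$, compatibly with the functors attached to inclusions $J\subset J'$. Since $\ell^m\Lambda=0$, the category of Definition \ref{def:generic} depends only on these quotients.
\end{proof}

\section{The derived Hecke algebra}

\subsection{Cohomology of bundles on the projective line}\label{ssec:bundles}

Let $\Gb$ be a connected reductive group over $\Fq$, and let $\Lambda$ be a commutative ring in which $p$ is invertible. Put
\[
H=\Gb(\Fq((\varpi))),\qquad K=\Gb(\Fq[[\varpi]]),\qquad E=C_c^\infty(K\backslash H,\Lambda).
\]
Then $\Hc=\Ext^*_H(E,E)=H^*(K,E)$.

Fix a rational Borel pair of $\Gb$. The letters $\lambda,\mu$ denote dominant cocharacters defined over $\Fq$, and $\Lb_\lambda$ is the centralizer of $\lambda$. Put
\[
\Gamma_0=\Gb(\Fq[\varpi^{-1}]),\qquad K_\lambda=K\cap\varpi^{-\lambda}K\varpi^{\lambda},\qquad A_\lambda=K\cap\varpi^{-\lambda}\Gamma_0\varpi^{\lambda}.
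\]
Let $\Ec_\lambda$ be the $\Gb$-bundle on $\mathbb{P}^1$ obtained by pushing out the $\mathbb{G}_m$-torsor $\mathbb{A}^2\setminus\{0\}\to\mathbb{P}^1$ along $\lambda$.

We use the following standard facts. Over $\Fqb$ they can be found in \cite{MT} and \cite[Section 2]{Zh1}. They descend to $\Fq$ by Lang's theorem, since all the stabilizers involved are connected.
\begin{enumerate}
\item[(a)] $H$ is the disjoint union of the double cosets $K\varpi^\lambda K$, and also of the double cosets $\Gamma_0\varpi^\lambda K$.
\item[(b)] If $\Gamma_0\varpi^\mu K$ meets $K\varpi^\lambda K$, then $\mu\leq\lambda$. For $\mu=\lambda$ the intersection is $\Gb(\Fq)\varpi^\lambda K$.
\item[(c)] Every $\Gb$-bundle on $\mathbb{P}^1$ is isomorphic to some $\Ec_\lambda$.
\item[(d)] Each of $K_\lambda$, $A_\lambda$ and $\Aut(\Ec_\lambda)$ is the semidirect product of $\Lb_\lambda(\Fq)$ with a normal pro-$p$ subgroup.
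\end{enumerate}
By (a) and Shapiro's lemma,
\[
\Hc=\bigoplus_\lambda H^*(K_\lambda,\Lambda).
\]

Let $u$ be the coordinate on $\mathbb{P}^1$, and let $\Gamma$ be the group of $\Gb$-valued points of $\mathbb{P}^1\setminus\{0,1\}$. Expanding at $u=\varpi$ and at $u=1-\varpi$ embeds $\Gamma$ as a discrete subgroup of $H\times H$. The first projection identifies $\Gamma\cap(H\times K)$ with $\Gamma_0$.

\begin{defi}
We put $\Ac=C_c^\infty(\Gamma\backslash(H\times H),\Lambda)$ and
\[
M=\Ext^*_{H\times H}(E\boxtimes E,\Ac)=H^*(K\times K,\Ac).
\]
\end{defi}

The $K\times K$-orbits on $\Gamma\backslash(H\times H)$ are the isomorphism classes of $\Gb$-bundles on $\mathbb{P}^1$ that are trivial away from $\{0,1\}$. The stabilizers are their automorphism groups. Shapiro's lemma gives
\begin{equation}\label{eq:M}
M=\bigoplus_{\Ec}H^*(\Aut(\Ec),\Lambda).
\end{equation}
The component at an orbit is obtained by restricting to the stabilizer of a point and evaluating functions at that point.

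Since $E$ is $\Lambda$-free, the functors $-\boxtimes E$ and $E\boxtimes-$ are exact. They give algebra maps $h\mapsto h_0=h\boxtimes1$ and $h\mapsto h_1=1\boxtimes h$ from $\Hc$ to $\Ext^*_{H\times H}(E\boxtimes E,E\boxtimes E)$. For homogeneous elements we have
\begin{equation}\label{eq:commute}
h_0\,h'_1=(-1)^{|h||h'|}\,h'_1\,h_0 .
\end{equation}
Both copies of $\Hc$ act on $M$ on the right, by the Yoneda product.

\subsection{The two actions}

\begin{lem}\label{lem:equal}
For all $v\in M$ and $h\in\Hc$, we have $v\cdot h_0=v\cdot h_1$.
\end{lem}

\begin{proof}
Let $\iota$ be the involution $u\mapsto1-u$ of $\mathbb{P}^1$. Exchanging the two factors of $H\times H$ preserves $\Gamma$ and acts on it by $\iota$. We obtain an automorphism $\iota$ of $M$ such that
\[
\iota(v\cdot h_0)=\iota(v)\cdot h_1 .
\]
It suffices to prove that $\iota$ is the identity of $M$. On the decomposition \eqref{eq:M}, it is induced by the pullback of bundles along $\iota$.

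By (c), consider a bundle $\Ec_\lambda$. The involution $\iota$ comes from an element of $\mathrm{GL}_2(\Fq)$, which acts on the torsor $\mathbb{A}^2\setminus\{0\}$. This gives an isomorphism $\iota^*\Ec_\lambda\cong\Ec_\lambda$ that commutes with the action of $\Lb_\lambda(\Fq)$.

So $\iota$ preserves the summand of $\Ec_\lambda$. It acts there through an automorphism of $\Aut(\Ec_\lambda)$ that fixes $\Lb_\lambda(\Fq)$ pointwise. By (d), restriction to $\Lb_\lambda(\Fq)$ is an isomorphism on cohomology with coefficients in $\Lambda$. Hence $\iota$ acts trivially.
\end{proof}

Let $v_0\in H^0(K\times K,\Ac)$ be the characteristic function of the orbit $\Gamma(K\times K)$ of the trivial bundle.

\begin{lem}\label{lem:faithful}
The map $\Hc\to M$, $h\mapsto v_0\cdot h_0$, is injective.
\end{lem}

\begin{proof}
Consider the $H\times K$-equivariant map $E\to\Ac$ that sends the characteristic function of $Kg$ to that of $\Gamma(Kg\times K)$. The class $v_0\cdot h_0$ is obtained by inflating $h\in H^*(K,E)$ to $K\times K$ and applying this map.

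We compute its component at the point $\Gamma(\varpi^\mu,1)$. The stabilizer of this point in $K\times K$ is identified with $A_\mu$ by the first projection. Evaluation at the point sends the characteristic function of $Kg$ to $1$ if $\varpi^\mu\in\Gamma_0Kg$, and to $0$ otherwise. On the summand of $E$ supported on $K\varpi^\lambda K$, it is therefore the sum of the values on the $A_\mu$-stable set
\[
\Sigma_{\lambda,\mu}=\{K\gamma\varpi^\mu:\ \gamma\in\Gamma_0,\ \gamma\varpi^\mu\in K\varpi^\lambda K\}.
\]
By (b), this set is empty unless $\mu\leq\lambda$.

Suppose that $\mu=\lambda$. By (b), each $\gamma$ that occurs has the form $g_0\gamma'$, with $g_0\in\Gb(\Fq)$ and $\gamma'\in\Gamma_0\cap\varpi^\lambda K\varpi^{-\lambda}$. Then $K\gamma\varpi^\lambda=K\varpi^\lambda a$, where $a=\varpi^{-\lambda}\gamma'\varpi^\lambda\in A_\lambda$. So $\Sigma_{\lambda,\lambda}$ is the single $A_\lambda$-orbit of $K\varpi^\lambda$, with stabilizer $A_\lambda\cap K_\lambda$. The corresponding component of our map is
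\begin{equation}\label{eq:diag}
H^*(K_\lambda,\Lambda)\xrightarrow{\ \mathrm{res}\ }H^*(A_\lambda\cap K_\lambda,\Lambda)\xrightarrow{\ \mathrm{cores}\ }H^*(A_\lambda,\Lambda).
\end{equation}

By (d), each of these three groups is the semidirect product of $\Lb_\lambda(\Fq)$ with a normal pro-$p$ subgroup. So the restrictions from $K_\lambda$ and from $A_\lambda$ to $A_\lambda\cap K_\lambda$ are bijective. Restriction from $A_\lambda$ followed by corestriction is multiplication by the index, which is a power of $p$. Hence \eqref{eq:diag} is bijective.

Now let $h\neq0$, and choose $\lambda$ maximal among the indices of its nonzero components. The component of $v_0\cdot h_0$ at $\Gamma(\varpi^\lambda,1)$ is the image under \eqref{eq:diag} of the $\lambda$-component of $h$. It is not zero.
\end{proof}

\subsection{Graded commutativity}

\begin{proof}[Proof of Theorem \ref{thm:B}]
First take $G(F)=H$ and $K$ as in Section \ref{ssec:bundles}. Let $h,h'\in\Hc$ be homogeneous, and put $\epsilon=(-1)^{|h||h'|}$. By Lemma \ref{lem:equal} and \eqref{eq:commute},
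\[
v_0\cdot(hh')_0=(v_0\cdot h_0)\cdot h'_1=\epsilon\,(v_0\cdot h'_1)\cdot h_0=\epsilon\,v_0\cdot(h'h)_0 .
\]
Lemma \ref{lem:faithful} gives $hh'=\epsilon\,h'h$.

In case (1), write $K=\mathcal{G}(\mathcal{O}_F)$ for a reductive model $\mathcal{G}$. The depth zero representations form a direct factor, so $\Hc(G,K;\Lambda)$ can be computed among them. By Proposition \ref{prop:unram}, it is isomorphic to the algebra just treated.

In case (2), the algebra $\Hc(G,K;\Lambda)$ is a direct sum of cohomology groups of profinite groups with trivial coefficients. Its formation therefore commutes with flat extension of scalars. By faithful flatness, we may assume that $\Lambda$ is a $\Zlb$-algebra.

After conjugation, $K=P_J$, where $J$ is the complement of a special vertex of $S$. Let $G'$ be the split simply connected group over $F$ with affine Weyl group $(W,S)$. Since $\sigma=\id$, the groups $G$ and $G'$ have the same type. The parahoric subgroup $P'_J\subset G'(F)$ is hyperspecial. The unipotent representations form a direct factor on both sides, so Theorem \ref{thm:A} gives an isomorphism of graded algebras
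\[
\Hc(G,K;\Lambda)\cong\Hc(G',P'_J;\Lambda).
\]
The right hand side is graded commutative by case (1).
\end{proof}

\begin{thebibliography}{BHLZ}

\bibitem[BHLZ]{BHLZ} A.~Beliakova, K.~Habiro, A.~Lauda and M.~\v{Z}ivkovi\'c, \emph{Trace decategorification of categorified quantum $\mathfrak{sl}_2$}, Math. Ann. 367 (2017).

\bibitem[BPW]{BPW} A.~Beliakova, K.~Putyra and S.~Wehrli, \emph{Quantum link homology via trace functor I}, Invent. Math. 215 (2019).

\bibitem[BR]{BR} R.~Bezrukavnikov and S.~Riche, \emph{A topological approach to Soergel theory}, in Representation theory and algebraic geometry, Birkh\"auser, 2022.

\bibitem[BY]{BY} R.~Bezrukavnikov and Z.~Yun, \emph{On Koszul duality for Kac--Moody groups}, Represent. Theory 17 (2013).

\bibitem[BM]{BM} M.~Brou\'e and J.~Michel, \emph{Blocs et s\'eries de Lusztig dans un groupe r\'eductif fini}, J. Reine Angew. Math. 395 (1989).

\bibitem[Et1]{Et1} A.~Eteve, \emph{Free monodromic Hecke categories and their categorical traces}, arXiv:2412.13323.

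\bibitem[Et2]{Et2} A.~Eteve, \emph{Tilting representations of finite groups of Lie type}, arXiv:2412.13326.

\bibitem[Et3]{Et3} A.~Eteve, \emph{Jordan decomposition, categorical traces and Deligne--Lusztig theory}, arXiv:2501.04113.

\bibitem[Et4]{Et4} A.~Eteve, \emph{Generic unipotent representations of finite reductive groups}, arXiv:2611.16014.

\bibitem[Fe]{Fe} T.~Feng, \emph{The spectral Hecke algebra}, preprint, 2019.

\bibitem[La]{La} T.~Lanard, \emph{Equivalence of categories between coefficient systems and systems of idempotents}, Represent. Theory 25 (2021).

\bibitem[Lu]{Lu} G.~Lusztig, \emph{Classification of unipotent representations of simple $p$-adic groups}, Int. Math. Res. Not. (1995); II, Represent. Theory 6 (2002).

\bibitem[MT]{MT} J.~Martens and M.~Thaddeus, \emph{Variations on a theme of Grothendieck}, preprint, 2012.

\bibitem[MS]{MS} R.~Meyer and M.~Solleveld, \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. 647 (2010).

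\bibitem[MV]{MV} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).

\bibitem[Pr]{Pr} A.~Prasad, \emph{Almost unramified discrete spectrum for split groups over $\mathbb{F}_q(t)$}, Duke Math. J. 113 (2002).

\bibitem[So]{So} M.~Solleveld, \emph{On unipotent representations of ramified $p$-adic groups}, Represent. Theory 27 (2023).

\bibitem[Ve]{Ve} A.~Venkatesh, \emph{Derived Hecke algebra and cohomology of arithmetic groups}, Forum Math. Pi 7 (2019).

\bibitem[Vi]{Vi} M.-F.~Vign\'eras, \emph{Schur algebras of reductive $p$-adic groups, I}, Duke Math. J. 116 (2003).

\bibitem[Zh1]{Zh1} X.~Zhu, \emph{An introduction to affine Grassmannians and the geometric Satake equivalence}, IAS/Park City Math. Ser. 24 (2017).

\bibitem[Zh2]{Zh2} X.~Zhu, \emph{Coherent sheaves on the stack of Langlands parameters}, arXiv:2008.02998.

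\bibitem[Zh3]{Zh3} X.~Zhu, \emph{Tame categorical local Langlands correspondence}, arXiv:2504.07482.

\end{thebibliography}

\end{document}
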